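\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Rplus}{\mathbb{R}_{\geq 0}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\KL}{\mathsf{D}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\CSP}[1]{\#\mathsf{CSP}_{\Delta,c}(#1)}
\newcommand{\NRCSP}[1]{\#\mathsf{NoRepeatCSP}_{\Delta,c}(#1)}

\begin{document}
\title{Symmetry breaking makes bounded-degree counting Constraint Satisfaction Problems hard to approximate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the approximation of counting CSPs at a prescribed degree bound $\Delta$, over any finite domain. The \emph{phases} of a constraint $f$ are the tuples of vectors at which $f$, viewed as a multilinear form, attains its $\ell_{\Delta/(\Delta-1)}$ norm. We prove that, if $f$ has connected support and no phase is invariant under the symmetries of $f$, then it is $\NP$-hard to approximate the partition function within an exponential factor on instances of degree $\Delta$. Nothing else is assumed about the phases. Consequently, approximation is $\NP$-hard (i) for $q$-colourings of triangle-free graphs whenever $3\leq q<\Delta$, (ii) for the antiferromagnetic Potts model whenever its edge weight is below $1-q/\Delta$, and (iii) for every positive symmetric constraint whose free energy on random $\Delta$-regular instances is not given by the first moment. Items (i) and (ii) extend results of Galanis, \v{S}tefankovi\v{c} and Vigoda from even $q$ to all $q$.
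\end{abstract}

\section{Introduction}

A counting \emph{Constraint Satisfaction Problem} (CSP) asks for the total weight of all assignments to a set of variables, where the weight is a product of local factors. Counting colourings, counting independent sets and computing the partition function of a spin system all have this form. The difficulty of approximation often depends on how many constraints a variable may appear in. A central aim of the area is to locate the value of this parameter at which a problem becomes hard.

We fix a set $[q]=\{1,\dots,q\}$ of \emph{spins} and a finite set $\Gamma$ of non-negative functions of tuples of spins, called the \emph{constraint language}. An instance $I$ applies functions from $\Gamma$ to tuples of variables, and its \emph{partition function} $Z_I$ is the sum, over all assignments of spins, of the product of these functions. Its \emph{degree} is the largest number of occurrences of a variable. For example, take the binary function that equals $\beta$ on equal spins and $1$ on unequal spins. An instance is then a graph, and $Z_I$ is the partition function of the Potts model. For $\beta=0$ it is the number of proper $q$-colourings.

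Galanis, Goldberg and Yang~\cite{GGY} classified the unweighted Boolean languages when the degree bound $\Delta$ is large. Each of them is exactly solvable in polynomial time, or is equivalent to counting independent sets in bipartite graphs, or is $\NP$-hard to approximate within an exponential factor. The second class has since been given subexponential algorithms by Liu and Yin~\cite{LY}. Hardness in the third class is proved above an unspecified degree $\Delta_0(\Gamma)$, and~\cite{GGY} leaves open what happens at a given degree.

At a given degree, the picture is clearest for antiferromagnetic two-spin systems on graphs. They can be approximated efficiently in the uniqueness region of the regular tree~\cite{Weitz,SST,LLY}, and are hard in the non-uniqueness region~\cite{Sly,SlySun,GSV2}. For more spins, the main general theorem is due to Galanis, \v{S}tefankovi\v{c} and Vigoda~\cite{GSV}. They consider the dominant phases of a binary interaction on the random bipartite $\Delta$-regular graph, and prove hardness when none of these is translation invariant. Their theorem has three further hypotheses:
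\begin{itemize}
\item the interaction is antiferromagnetic,
\item every dominant phase is a non-degenerate maximum, and
\item the dominant phases are images of one another under permutations of the spins.
\end{itemize}
Checking the last two requires finding all dominant phases. For colourings with $q<\Delta$, and for the Potts model with $\beta<1-q/\Delta$, this was done in~\cite{GSV} when $q$ is even. As far as we know, hardness up to these thresholds has remained open for odd $q$. (A recent preprint~\cite{Bip} proves $\NP$-hardness for colourings of bounded-degree \emph{bipartite} graphs, a restriction that we do not consider.)

In this paper we remove all three hypotheses, and we allow constraints of any arity. As in~\cite{GGY}, we consider the following problem, where $c>1$.
\begin{description}
\item[\it Name] $\CSP{\Gamma}$.
\item[\it Instance] An instance $I$ over $\Gamma$ with $n$ variables and degree at most $\Delta$.
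\item[\it Output] A number that is within a factor $c^n$ of $Z_I$.
\end{description}
We regard $f:[q]^k\to\Rplus$ as the multilinear form
\[
f(x_1,\dots,x_k)=\sum_{b\in[q]^k}f(b)\,x_1(b_1)\cdots x_k(b_k),\qquad x_1,\dots,x_k\in\Rplus^q.
\]
The following is our result in the case where $f$ is symmetric in its arguments. The term ``connected'' is defined in Section~\ref{sec:defs}. It covers every strictly positive function, as well as the constraints for independent sets and for colourings with $q\geq3$.

\begin{theorem}\label{thm:simple}
Let $f$ be a connected symmetric function of arity $k\geq 2$. Let $\Delta\geq2$ and $p=\Delta/(\Delta-1)$. If
\[
\max_{\|x_1\|_p=\dots=\|x_k\|_p=1}f(x_1,\dots,x_k)\;>\;\max_{\|u\|_p=1}f(u,\dots,u),
\]
then there is a $c>1$ such that $\CSP{\{f\}}$ is $\NP$-hard.
\end{theorem}

The full statement, Theorem~\ref{thm:main}, also covers functions that are only partly symmetric, and languages that realise such functions. The reduction is deterministic.

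To apply Theorem~\ref{thm:simple} one only has to beat the best symmetric point. There is no need to find the maximisers. For the Potts model, a second-derivative calculation suffices.

\begin{corollary}\label{cor:potts}
Let $q\geq3$, $\Delta>q$ and $0\leq\beta<1-q/\Delta$. There is a $c>1$ such that it is $\NP$-hard to approximate the partition function of the $q$-state Potts model with parameter $\beta$ within a factor $c^n$, on $n$-vertex triangle-free graphs of maximum degree at most $\Delta$. In particular, this holds for counting $q$-colourings whenever $3\leq q<\Delta$.
\end{corollary}

The theorem also connects random instances with worst-case instances. The next corollary says that a failure of the first-moment (``annealed'') prediction, as in a condensation transition, forces hardness at the same degree.

\begin{corollary}\label{cor:random}
Let $f$ be strictly positive and symmetric, of arity $k\geq2$, and let $\Delta\geq2$. Let $I_n$ be the random $\Delta$-regular instance on $n$ variables in the configuration model, where $k$ divides $\Delta n$. At least one of the following holds.
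\begin{enumerate}
\item $\frac1n(\log \E Z_{I_n}-\log Z_{I_n})\to0$ in probability.
\item There is a $c>1$ such that $\CSP{\{f\}}$ is $\NP$-hard.
\end{enumerate}
\end{corollary}

These results give only the hardness side of a classification. We do not give an algorithm when the hypothesis of Theorem~\ref{thm:main} fails, so a full dichotomy at each degree remains open.

\section{Definitions and Statement of Main Result}\label{sec:defs}

The problem $\NRCSP{\Gamma}$ is the restriction of $\CSP{\Gamma}$ to \emph{repeat-free} instances, in which each constraint involves distinct variables. A repeat-free instance over a single $k$-ary function $f$ is described by a \emph{$k$-tuple hypergraph} $H$, whose \emph{hyperarcs} are $k$-tuples of distinct vertices. We write $Z_{f;H}$ for its partition function. The support of $f$ is denoted by $R_f$.

\begin{definition}
A function $f:[q]^k\to\Rplus$ is \emph{connected} if every spin occurs in every position of some tuple in $R_f$, and any two tuples in $R_f$ are joined by a sequence of tuples in $R_f$ in which consecutive members differ in one position.
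\end{definition}

\begin{definition}
Let $\Delta\geq2$ and $p=\Delta/(\Delta-1)$. Let $\|f\|$ be the maximum of $f(x_1,\dots,x_k)$ over non-negative vectors with $\|x_1\|_p=\dots=\|x_k\|_p=1$. A tuple $x=(x_1,\dots,x_k)$ that attains the maximum is a \emph{phase} of $f$ at degree $\Delta$. The compact set of all phases is denoted by $\M$.
\end{definition}

Let $\Aut(f)$ be the group of permutations $h$ of $[k]$ such that $f(b_{h(1)},\dots,b_{h(k)})=f(b)$ for all $b$. It acts on $\M$ by $(hx)_i=x_{h^{-1}(i)}$.

\begin{definition}
The function $f$ \emph{breaks symmetry} at degree $\Delta$ if no phase of $f$ at degree $\Delta$ is fixed by all of $\Aut(f)$.
\end{definition}

\begin{definition}
A language $\Gamma$ \emph{realises} $f$ with degrees $(d,\Delta)$ if there is an instance over $\Gamma$ with distinct variables $v_1,\dots,v_k$ such that:
\begin{itemize}
\item each $v_i$ has degree at most $d$, and every other variable has degree at most $\Delta$;
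\item for each $b\in[q]^k$, the assignments that map $(v_1,\dots,v_k)$ to $b$ have total weight $f(b)$.
\end{itemize}
\end{definition}

Our main result is proved in Section~\ref{sec:final}. Theorem~\ref{thm:simple} is the case where $\Gamma=\{f\}$, $d=1$ and $\Aut(f)$ contains all permutations.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a constraint language that realises a connected function $f$ of arity $k\geq2$ with degrees $(d,\Delta)$, where $\Delta\geq 2d\geq2$. If $f$ breaks symmetry at degree $\lfloor\Delta/d\rfloor$, then there is a $c>1$ such that $\CSP{\Gamma}$ is $\NP$-hard. If the realisation is repeat-free, then the same holds for $\NRCSP{\Gamma}$.

When $\Gamma=\{f\}$ and $d=1$, the hard instances can be taken to be $k$-tuple hypergraphs with distinct hyperarcs. If in addition $k=2$, they can be taken to be simple triangle-free graphs.
\end{theorem}

\section{Overview of the Proof of Theorem~\ref{thm:main}}\label{sec:overview}

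The standard reduction~\cite{DFJ,MWW,Sly} replaces each vertex of a Max-Cut instance by a random bipartite graph. Each of these gadgets chooses a phase, and sparse connections between gadgets reward some pairs of phases more than others. To make this work, earlier proofs needed a precise description of the phases. In general there is no such description, and $\M$ need not even be finite. For example, if $f(b,b')=1-\cos(2\pi(b-b')/q)$ and $q>\Delta$, then any non-uniform phase can be rotated through an arbitrary angle.

We therefore treat $\M$ as an arbitrary compact space, and extract only the following property from symmetry breaking.

\begin{definition}
Let $X$ be a compact metric space. A continuous symmetric function $J:X\times X\to\mathbb R$ is \emph{frustrated} if $\max_{x,y}J(x,y)>\max_xJ(x,x)$. For a loopless multigraph $G$ and a labelling $\mathbf x$ of its vertices by points of $X$, let $\val_J(\mathbf x)=\sum_{vw\in E(G)}J(x_v,x_w)$. Let $\opt_J(G)$ be the maximum of $\val_J$.
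\end{definition}

In Section~\ref{sec:phases} we define a function $J_f$ on $\M\times\M$ and show that it is frustrated when $f$ breaks symmetry. The proof then has two independent parts. The first shows that frustration alone implies hardness.

\begin{theorem}\label{thm:compact}
Let $J$ be a frustrated function on a compact metric space. There are $D$ and $\gamma>0$ such that it is $\NP$-hard to approximate $\opt_J(G)$ within an additive error of $\gamma|E(G)|$, on loopless multigraphs of maximum degree at most $D$.
\end{theorem}

For finite $X$, hardness of exact optimisation belongs to the theory of finite-valued CSPs~\cite{TZ}. Discretising an infinite $X$ does not help, because the discretisation error may exceed the hardness gap. The case of a sphere with $J(x,y)=-\langle x,y\rangle$ was treated by Piddock~\cite{Piddock} by induction on the dimension. Our proof, in Section~\ref{sec:compact}, uses a descent with no notion of dimension. Either a triangle of $J$-constraints behaves like the Boolean not-all-equal constraint, or we can restrict the variables so that they avoid a ball around one of their currently allowed values. By compactness, the second alternative can occur only finitely often.

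The second part shows that partition functions can simulate $\opt_{J_f}$.

\begin{theorem}\label{thm:simulate}
Let $f$ be connected, of arity $k\geq2$, with $|\Aut(f)|\geq2$, and let $\Delta\geq2$. For all $D$ and $\epsilon>0$ there are an integer $s$ and a polynomial-time algorithm that does the following. Given a loopless multigraph $G$ of maximum degree at most $D$, it outputs an integer $m_H$ and a $k$-tuple hypergraph $H$, with degree at most $\Delta$ and $O(|E(G)|)$ vertices, such that
\[
\big|\log Z_{f;H}-m_H\log\|f\|-s\cdot\opt_{J_f}(G)\big|\leq\epsilon s|E(G)|.
\]
The hyperarcs of $H$ are distinct. If $k=2$, then $H$ is a simple triangle-free graph.
\end{theorem}

This is proved in Section~\ref{sec:gadgets}. As in~\cite{GSV}, the moments of the gadget's partition function are controlled by the multiplicativity of a norm under tensor products. We also use the equality case of this multiplicativity, which determines all joint moments up to a factor that is subexponential in the number of terminals. Such crude estimates are enough because the gadgets have constant size, so we only need one good gadget to exist. This is why no non-degeneracy hypothesis is needed.

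\section{Notation and results from the literature}\label{sec:literature}

Logarithms are natural. We write $\Ent$ for entropy and $\KL(\cdot\|\cdot)$ for relative entropy. Powers of vectors are taken entrywise, and products of metric spaces carry the maximum metric. We use the Paley--Zygmund inequality $\Pr(Y\geq\E Y/2)\geq(\E Y)^2/(4\E Y^2)$ for $Y\geq0$, and the following two inequalities.

\begin{lemma}[Finner~\cite{Finner}]\label{lem:finner}
Let $Y_1,\dots,Y_n$ be non-negative functions of a family of independent random variables, and suppose that each variable is an argument of at most two of the functions. Then $\E\prod_iY_i\leq\prod_i(\E Y_i^2)^{1/2}$.
\end{lemma}

\begin{lemma}[McDiarmid~\cite{McD}]\label{lem:mcd}
Let $\rho$ be a product distribution on $N$ coordinates and let $A$ be a set with $\rho(A)\geq e^{-a}$. The expected Hamming distance from a sample of $\rho$ to $A$ is at most $\sqrt{aN/2}$.
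\end{lemma}

Our source of hardness is the following theorem, in which hyperedges are counted with multiplicity. It is the case $Q=k=2$ of Guruswami and Lee~\cite[Theorem~1.1]{GL}, which builds on Guruswami, H{\aa}stad and Sudan~\cite{GHS}.

\begin{theorem}\label{thm:GL}
For every integer $C\geq2$ there is a $\gamma>0$ such that it is $\NP$-hard to distinguish the following two cases for a $4$-uniform hypergraph.
\begin{enumerate}
\item Some $2$-colouring of the vertices makes no hyperedge monochromatic.
\item Every $C$-colouring makes at least a $\gamma$ fraction of the hyperedges monochromatic.
\end{enumerate}
\end{theorem}

We need this for bounded degree, which follows by a routine sparsification (cf.~\cite{Trevisan}).

\begin{lemma}\label{lem:bounded}
Theorem~\ref{thm:GL} remains true, with $\gamma/2$ in place of $\gamma$, for hypergraphs whose degree is bounded in terms of $C$.
\end{lemma}
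\begin{proof}
Let $\lambda=\gamma/(8\sqrt C)$. Replace each vertex $v$ by the cloud of pairs $(v,e)$ with $v\in e$. On each cloud, construct a $D_0$-regular multigraph whose non-trivial normalised eigenvalues are at most $\lambda$ in absolute value, where $D_0$ depends only on $\lambda$ (see~\cite[Chapter~21]{AB}). Replace each hyperedge $e$ by the $D_0^4$ hyperedges obtained by choosing a neighbour of $(v,e)$ for each $v\in e$. The new degree is $D_0^4$, and Case~1 is preserved.

In Case~2, fix a $C$-colouring of the new hypergraph. Let $\mu_v$ be the distribution of colours in the cloud of $v$, and let $\mu_{v,e}$ be the distribution among the neighbours of $(v,e)$. Within each cloud, the average of $\|\mu_{v,e}-\mu_v\|_2^2$ is at most $\lambda^2$, so the average of $\|\mu_{v,e}-\mu_v\|_1$ is at most $\lambda\sqrt C$. Colouring each original vertex $v$ independently according to $\mu_v$ gives an expected monochromatic fraction of at least $\gamma$. The monochromatic fraction in the new hypergraph is therefore at least $\gamma-4\lambda\sqrt C=\gamma/2$.
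\end{proof}

\section{Phases, links and frustration}\label{sec:phases}

In this section $\Delta\geq2$ is fixed, and $p=\Delta/(\Delta-1)$.

\subsection{Basic properties of phases}

For a tuple $x$ of non-negative vectors with $f(x)>0$, let $\nu_x$ be the distribution on $[q]^k$ given by $\nu_x(b)=f(b)\prod_ix_i(b_i)/f(x)$.

\begin{lemma}\label{lem:basic}
Let $f$ be a non-zero function and let $x$ be a phase of $f$.
\begin{enumerate}
\item A phase that agrees with $x$ in $k-1$ positions is equal to $x$.
\item The $i$-th marginal of $\nu_x$ is $x_i^p$.
\item If $f$ is connected, then all entries of all the vectors $x_i$ are positive.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $w_i$ be the vector representing the linear form $f(x_1,\dots,x_{i-1},\cdot,x_{i+1},\dots,x_k)$. The vector $x_i$ maximises this form on the non-negative part of the unit sphere of $\ell_p$, and the maximum is $\|f\|>0$. By the equality case of H\"older's inequality,
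\begin{equation}\label{eq:lagrange}
w_i=\|f\|\,x_i^{p-1}.
\end{equation}
This gives Items~1 and~2. For Item~3, call $b\in R_f$ \emph{active} if $x_i(b_i)>0$ for all $i$. Some tuple is active. If $b$ is active and $b'\in R_f$ differs from it only in position $i$, then $w_i(b'_i)>0$, so $b'$ is active by~\eqref{eq:lagrange}. By connectivity every tuple in $R_f$ is active, and every spin occurs in every position of such a tuple.
\end{proof}

By compactness, the entries of the phases of a connected function are bounded away from~$0$.

For $k$-ary functions $f$ and $g$, let $f\otimes g$ be the function on pairs of spins whose value at $((b_i,b_i'))_{i\in[k]}$ is $f(b)g(b')$. If $f$ and $g$ are connected, then so is $f\otimes g$. For $k=2$, the first assertion of the next lemma is the multiplicativity of matrix norms used in~\cite{GSV}.

\begin{lemma}\label{lem:tensor}
Let $f$ and $g$ be connected. Then $\|f\otimes g\|=\|f\|\,\|g\|$. The phases of $f\otimes g$ are exactly the tuples $(x_i\otimes y_i)_{i\in[k]}$, where $x$ is a phase of $f$ and $y$ is a phase of $g$.
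\end{lemma}
\begin{proof}
Let $z_1,\dots,z_k$ be non-negative unit vectors indexed by pairs of spins, and put $x_i(a)=\|z_i(a,\cdot)\|_p$. Then $\|x_i\|_p=1$ and
\[
(f\otimes g)(z)=\sum_bf(b)\,g\big(z_1(b_1,\cdot),\dots,z_k(b_k,\cdot)\big)\leq\|g\|\,f(x)\leq\|g\|\,\|f\|.
\]
Products of phases attain this bound. Conversely, suppose that equality holds. Then $x$ is a phase of $f$, so its entries are positive. Moreover, for each $b\in R_f$ the tuple $y^b=(z_i(b_i,\cdot)/x_i(b_i))_{i\in[k]}$ is a phase of $g$. If $b,b'\in R_f$ differ in one position, then $y^b=y^{b'}$ by Item~1 of Lemma~\ref{lem:basic}. By connectivity, $y^b$ is the same phase $y$ for all $b\in R_f$. Hence $z_i=x_i\otimes y_i$ for every $i$.
\end{proof}

\subsection{Links}

For the rest of this section, $f$ is connected. Let $\Phi_i$ be the $q\times q^{k-1}$ matrix of values of $f$, with rows indexed by the spin in position $i$. Put
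\[
K_i=\Phi_i\Phi_i^{\mathsf T},\qquad L_i=K_i^q.
\]
The matrix $K_i$ is realised by two hyperarcs that share $k-1$ new vertices and have the two endpoints in position $i$. Putting $q$ of these in series gives a \emph{chain} that realises $L_i$. The endpoints of a chain have degree~$1$, and its other vertices have degree~$2$. Note that $L_{h(i)}=L_i$ for $h\in\Aut(f)$.

\begin{lemma}\label{lem:CS}
All entries of $L_i$ are positive. For phases $x$ and $y$,
\[
(x_i^{\mathsf T}L_iy_i)^2\leq(x_i^{\mathsf T}L_ix_i)(y_i^{\mathsf T}L_iy_i),
\]
with equality only if $x_i=y_i$.
\end{lemma}
\begin{proof}
Since $f$ is connected, $K_i$ is irreducible and has a positive diagonal, so $L_i$ is positive. It is also positive semidefinite, with the same kernel as $\Phi_i^{\mathsf T}$. The inequality is Cauchy--Schwarz. Equality implies $\Phi_i^{\mathsf T}x_i=\lambda\Phi_i^{\mathsf T}y_i$ for some $\lambda>0$. Let $x'$ be $x$ with $x_i$ replaced by $y_i$. Then $\|f\|=f(x)=\lambda f(x')\leq\lambda\|f\|$, so $\lambda\geq1$. Exchanging the roles of $x$ and $y$ gives $\lambda\leq1$. Thus $x'$ is a phase, and $x'=x$ by Lemma~\ref{lem:basic}.
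\end{proof}

For $x,y\in\M$, define
\begin{equation}\label{eq:J}
F(x,y)=\sum_{i=1}^k\log(x_i^{\mathsf T}L_iy_i),\qquad J_f(x,y)=\sum_{h\in\Aut(f)\setminus\{\mathrm{id}\}}F(x,hy).
\end{equation}
The function $F$ is continuous and symmetric, and $F(hx,hy)=F(x,y)$. It follows that $J_f$ is continuous and symmetric.

\begin{lemma}\label{lem:frustrated}
If $f$ breaks symmetry, then $|\Aut(f)|\geq2$ and $J_f$ is frustrated.
\end{lemma}
\begin{proof}
Let $x$ maximise $J_f(x,x)$. By hypothesis there is a $g\in\Aut(f)$ with $gx\neq x$. Since $F(gx,gx)=F(x,x)$, Lemma~\ref{lem:CS} gives $F(x,gx)<F(x,x)$. Therefore
\[
J_f(x,gx)=\sum_{h\neq g}F(x,hx)=J_f(x,x)+F(x,x)-F(x,gx)>J_f(x,x).\qedhere
\]
\end{proof}

\section{Frustrated functions on compact spaces are hard to optimise}\label{sec:compact}

In this section we prove Theorem~\ref{thm:compact}. Fix a frustrated function $J$ on a compact metric space~$X$.

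\subsection{Enforcing relations}

A function on $X^m$ is \emph{expressible} if it has the form
\[
(x_1,\dots,x_m)\mapsto c_0+\max_{x_{m+1},\dots,x_{m'}\in X}\ \sum_{vw\in E(G)}J(x_v,x_w)
\]
for a real $c_0$ and a loopless multigraph $G$ on $[m']$. Expressible functions are continuous. They are closed under sums and under maximising over arguments.

\begin{definition}
A non-empty closed set $R\subseteq X^m$ is \emph{enforceable} if, for all $\epsilon,W>0$, there is an expressible function $g$ such that $g\geq0$ on $R$, $g\leq\epsilon$ everywhere, and $g\leq-W$ at all points whose distance from $R$ is at least $\epsilon$.
\end{definition}

The set $X^m$ is enforceable, and enforceability is preserved by permuting coordinates and by adding unconstrained coordinates.

\begin{lemma}\label{lem:closure}
The following sets are enforceable:
\begin{enumerate}
\item a projection of an enforceable set onto some of its coordinates;
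\item a non-empty intersection of two enforceable sets;
\item the set $R'$ of maximisers of an expressible function $\psi$ on an enforceable set $R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $\epsilon$ and $W$. For Item~1, maximise $g$ over the discarded coordinates.

For Item~2, use compactness to choose $\epsilon'\leq\epsilon/2$ so that every point within $\epsilon'$ of both sets has distance less than $\epsilon$ from their intersection. Add functions that enforce the two sets with parameters $\epsilon'$ and $W+\epsilon$.

For Item~3, assume that $\max_R\psi=0$. By compactness there are $\theta,\epsilon_1>0$ such that $\psi\leq-\theta$ at every point that is within $\epsilon_1$ of $R$ and has distance at least $\epsilon$ from $R'$. Choose an integer $N\geq(W+\epsilon)/\theta$. Then choose $\epsilon'\leq\min\{\epsilon_1,\epsilon/2\}$ so that $N\psi\leq\epsilon/2$ within distance $\epsilon'$ of $R$. If $g$ enforces $R$ with parameters $\epsilon'$ and $W+N\max|\psi|$, then $N\psi+g$ has the required properties.
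\end{proof}

\subsection{A not-all-equal test}

We now work with pairs of points. Let $P=X^2$. For $x=(x^1,x^2)$ and $y=(y^1,y^2)$ in $P$, put
\[
\bar x=(x^2,x^1),\qquad\langle x,y\rangle=J(x^1,y^1)+J(x^2,y^2).
\]
The function $\langle\cdot,\cdot\rangle$ is symmetric and expressible, and $\langle\bar x,\bar y\rangle=\langle x,y\rangle$. Let
\[
\alpha=2\max J,\qquad\kappa=\alpha-2\max_{u\in X}J(u,u)>0,\qquad N=\{x\in P:J(x^1,x^2)=\max J\}.
\]
The set $N$ is enforceable and closed under $x\mapsto\bar x$. For all $x,y\in P$ we have $\langle x,y\rangle\leq\alpha$ and $\langle x,x\rangle\leq\alpha-\kappa$. For $x\in N$ we have $\langle x,\bar x\rangle=\alpha$.

Choose $\epsilon_0>0$ so that $\langle\cdot,\cdot\rangle$ changes by at most $\kappa/10$ when one argument moves by at most~$\epsilon_0$. Partition $P$ into finitely many sets of diameter at most $\epsilon_0/2$, and call these sets \emph{colours}. It is important that $\kappa$ and the colours do not depend on the parameter $\eta$ in the next lemma.

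\begin{lemma}\label{lem:test}
For every $\eta\in(0,\kappa/4]$ there are an expressible function $T:P^4\to\mathbb R$ and a point $w\in P$ such that:
\begin{enumerate}
\item $T\geq0$ on every non-constant tuple in $\{w,\bar w\}^4$;
\item $T\leq5\eta$ everywhere;
\item $T\leq5\eta-\kappa$ on every tuple whose four entries have the same colour.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $\epsilon>0$ so that $\langle\cdot,\cdot\rangle$ changes by at most $\eta$ when one argument moves by less than~$\epsilon$. For $j\geq0$, call an enforceable set $Q\subseteq N^{j+1}$ a \emph{frame} of length $j$ if:
\begin{itemize}
\item in each tuple of $Q$, any two entries are at distance at least $\epsilon$; and
\item for each $r\in N^j$, the set $Q(r)=\{x:(r,x)\in Q\}$ is closed under $x\mapsto\bar x$.
\end{itemize}
The set $N$ is a frame of length $0$. Since $P$ is compact, the length of a frame is bounded. Fix a frame $Q$ of maximum length, and let
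\[
\beta=\max_{(r,x)\in Q}\langle x,x\rangle\leq\alpha-\kappa.
\]
Let $(r^*,w)\in Q$ attain this maximum. Define
\[
S(x,y)=\langle x,y\rangle+\langle x,\bar y\rangle,\qquad
\Delta_3(x,y,z)=\langle x,y\rangle+\langle y,z\rangle+\langle z,x\rangle.
\]

\medskip\noindent\textbf{Fact 1.} \emph{For all $r$ and all $x,y\in Q(r)$, we have $S(x,y)\leq\alpha+\beta+\eta$.}

Suppose not. Let $Q'$ be the set of maximisers of $S(x,y)$ on $\{(r,x,y):x,y\in Q(r)\}$. It is enforceable by Lemma~\ref{lem:closure}, and it is closed under $y\mapsto\bar y$. If $x,y\in Q(r)$ are at distance less than $\epsilon$, then $S(x,y)\leq(\beta+\eta)+\alpha$, so $(r,x,y)\notin Q'$. Hence $Q'$ is a longer frame, a contradiction.

\medskip\noindent\textbf{Fact 2.} \emph{For all $r$ and all $x,y,z\in Q(r)$, we have $\Delta_3(x,y,z)\leq2\alpha+\beta+2\eta$.}

Consider the function
\[
\Psi(x,y,z,z')=\langle x,z\rangle+\langle y,z\rangle+\langle x,z'\rangle+\langle\bar y,z'\rangle
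\]
on the enforceable set $\{(r,x,y,z,z'):x,y,z,z'\in Q(r)\}$. We have $\Psi(x,y,z,\bar x)=\Delta_3(x,y,z)+\alpha$. So if Fact~2 fails, the maximum of $\Psi$ exceeds $3\alpha+\beta+2\eta$. Let $Q'$ be the projection of the set of maximisers onto $(r,x,y)$. It is enforceable. It is closed under $y\mapsto\bar y$, because $\Psi(x,\bar y,z',z)=\Psi(x,y,z,z')$. If $x$ and $y$ are at distance less than $\epsilon$, then Fact~1 gives
\[
\Psi(x,y,z,z')\leq2\alpha+S(z',x)+\eta\leq3\alpha+\beta+2\eta,
\]
so $(r,x,y)\notin Q'$. Again $Q'$ is a longer frame, a contradiction.

\medskip
Now let $U$ be the enforceable set of tuples $(r,x_1,x_2,x_3,x_4,y)$ with $x_1,\dots,x_4,y\in Q(r)$, and let
\[
\Theta=\Delta_3(x_1,x_2,y)+\Delta_3(x_3,x_4,\bar y)-4\alpha-2\beta.
\]
We record three properties of $\Theta$ on $U$.
\begin{enumerate}
\item[(a)] Let $(x_1,\dots,x_4)\in\{w,\bar w\}^4$ be non-constant. Take $y=\bar x_1$ if $x_1=x_2$, and $y=x_3$ otherwise. Then both $(x_1,x_2,y)$ and $(x_3,x_4,\bar y)$ are non-constant, so each has $\Delta_3=2\alpha+\beta$. With $r=r^*$, this gives a point of $U$ at which $\Theta=0$.
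\item[(b)] By Fact~2, $\Theta\leq4\eta$ on $U$.
\item[(c)] Consider a point of $U$ at which $x_1,\dots,x_4$ are pairwise within $\epsilon_0$. Then $\langle x_1,x_2\rangle$ and $\langle x_3,x_4\rangle$ are at most $\beta+\kappa/10$. The four terms involving $y$ sum to at most $2S(x_1,y)+3\kappa/10$. By Fact~1,
\[
\Theta\leq-2(\alpha-\beta)+2\eta+\kappa/2\leq-\kappa.
\]
\end{enumerate}
Choose $\epsilon'\leq\min\{\epsilon_0/4,\eta/2\}$ so that $\Theta$ changes by at most $\eta/2$ over distance $\epsilon'$. Let $g$ enforce $U$ with parameters $\epsilon'$ and $\kappa+\max|\Theta|$, and set $T(x_1,\dots,x_4)=\max_{r,y}(\Theta+g)$. Item~1 follows from~(a). At a point whose distance from $U$ is at least $\epsilon'$, we have $\Theta+g\leq-\kappa$. At any other point, $\Theta+g$ exceeds the value of $\Theta$ at a nearest point of $U$ by at most $\eta$. Items~2 and~3 now follow from~(b) and~(c).
\end{proof}

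\subsection{Proof of Theorem~\ref{thm:compact}}

Let $C$ be the number of colours. Let $\gamma_0\leq1$ be the monochromatic fraction guaranteed by Lemma~\ref{lem:bounded} for this $C$, and apply Lemma~\ref{lem:test} with $\eta=\gamma_0\kappa/10$.

Given a bounded-degree $4$-uniform hypergraph with $m$ hyperedges, construct $G$ as follows. Represent each vertex by two vertices of $G$, so that it receives a label in $P$. For each hyperedge, add a copy of the multigraph that expresses $T$, with fresh auxiliary vertices. Then $G$ is loopless, has bounded degree, and has $\Theta(m)$ edges. Up to a fixed multiple of $m$, $\opt_J(G)$ is the maximum, over labellings by $P$, of the sum of $T$ over the hyperedges.

In Case~1 of Theorem~\ref{thm:GL}, the labels $w$ and $\bar w$ show that this maximum is at least $0$. In Case~2, the colours of the labels form a $C$-colouring, so the maximum is at most $(5\eta-\gamma_0\kappa)m=-\gamma_0\kappa m/2$. The gap is a fixed positive multiple of $|E(G)|$. \qed

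\section{Random gadgets simulate phases}\label{sec:gadgets}

In this section we prove Theorem~\ref{thm:simulate}. Throughout, $f$ is connected and $\Delta\geq2$.

\subsection{The gadget and its moments}

The gadget $B$ has parts $V_1,\dots,V_k$. Each part contains $n$ \emph{inner} vertices with $\Delta$ half-edges each, and $t$ \emph{terminals} with $\Delta-1$ half-edges each. Let $m=\Delta n+(\Delta-1)t$. For each part, choose a uniformly random bijection from its half-edges to $[m]$, independently. The $j$-th hyperarc has in position $i$ the vertex of $V_i$ whose half-edge is mapped to $j$. Asymptotic statements refer to $n\to\infty$ with $t=\Theta(\sqrt n)$.

For an assignment $\tau$ to the terminals, let $Z_B(\tau)$ be the total weight of its extensions to $B$. For a tuple $x=(x_1,\dots,x_k)$ of vectors, let $x(\tau)$ be the product of $x_i(\tau_v)$ over all $i$ and all terminals $v\in V_i$. Define
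\[
M(\tau)=\max_{x\in\M}x(\tau),\qquad Y(\tau)=\frac{Z_B(\tau)}{\|f\|^m\,M(\tau)}.
\]

\begin{lemma}\label{lem:first}
$\E\,Y(\tau)=e^{o(t)}$, uniformly in $\tau$.
\end{lemma}
\begin{proof}
Let $\theta_i\in\mathbb Z^q$ count the spins of the terminals in $V_i$. Consider an extension of $\tau$ whose inner vertices in $V_i$ have empirical distribution $\alpha_i$. The half-edges of $V_i$ then have empirical distribution $\beta_i$, where
\begin{equation}\label{eq:beta}
m\beta_i=\Delta n\alpha_i+(\Delta-1)\theta_i.
\end{equation}
The sequence of spins in position $i$ of the hyperarcs is uniform among sequences with these frequencies, independently for each $i$. Summing over the empirical distribution $\nu$ of the tuples of spins on the hyperarcs, we obtain
\[
\E Z_B(\tau)=\sum_\nu\binom{m}{m\nu}\prod_{b\in R_f}f(b)^{m\nu(b)}\prod_{i=1}^k\binom{n}{n\alpha_i}\Big/\binom{m}{m\beta_i}.
\]
Here $\nu$ ranges over the distributions on $R_f$ for which $m\nu$ is integral and the vectors $n\alpha_i$, defined by~\eqref{eq:beta} from the marginals $\beta_i$ of $\nu$, are non-negative and integral. There are $n^{O(1)}$ terms.

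Put $u_i=\beta_i^{1/p}$, so that $\|u_i\|_p=1$. Expanding the relative entropies, and using~\eqref{eq:beta} in the second line, gives
\begin{align*}
\Ent(\nu)+\sum_b\nu(b)\log f(b)-\frac1p\sum_i\Ent(\beta_i)&=\log f(u)-\KL(\nu\|\nu_u),\\
n\Ent(\alpha_i)-\frac m\Delta\Ent(\beta_i)&=-n\KL(\alpha_i\|\beta_i)+\sum_{a\in[q]}\theta_i(a)\log u_i(a).
\end{align*}
Since $1/p+1/\Delta=1$, Stirling's formula shows that the term indexed by $\nu$ is
\begin{equation}\label{eq:term}
f(u)^m\,u(\tau)\,\exp\Big(-m\KL(\nu\|\nu_u)-n\sum_i\KL(\alpha_i\|\beta_i)+O(\log n)\Big).
\end{equation}

\emph{Upper bound.} Fix a small $\epsilon>0$. The entries of phases are bounded away from $0$, so if $u$ is within $\epsilon$ of $\M$ then $u(\tau)\leq M(\tau)e^{O(\epsilon t)}$. Otherwise $f(u)\leq\|f\|e^{-c}$ for some $c=c(\epsilon)>0$. In this case $f(u)^mu(\tau)\leq\|f\|^mM(\tau)$ for large $n$, because $u(\tau)\leq1$, $M(\tau)\geq e^{-O(t)}$ and $t=o(m)$. Hence $\E Y(\tau)\leq n^{O(1)}e^{O(\epsilon t)}$. As $\epsilon$ is arbitrary, this is the required bound.

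\emph{Lower bound.} Let $x\in\M$ attain $M(\tau)$. By Lemma~\ref{lem:basic}, $\nu_x$ has marginals $x_i^p$ and is bounded away from $0$ on $R_f$. Since $m\equiv(\Delta-1)t\pmod\Delta$, there are integer vectors $m\beta_i=mx_i^p+O(1)$, each with sum $m$, that are congruent to $(\Delta-1)\theta_i$ modulo $\Delta$.

Round $m\nu_x$ to an integer vector on $R_f$ with sum $m$. Moving one unit between two tuples that differ only in position $i$ changes only the $i$-th marginal. Since $f$ is connected, $O(1)$ such moves make the marginals equal to the vectors $m\beta_i$. For large $n$ this gives an admissible $\nu$ with
\[
\nu=\nu_x+O(1/n),\qquad u=x+O(1/n),\qquad\alpha_i=\beta_i+O(t/n).
\]
For this $\nu$ we have $f(u)^mu(\tau)=\|f\|^mM(\tau)e^{O(1)}$, $m\KL(\nu\|\nu_u)=O(1)$ and $n\KL(\alpha_i\|\beta_i)=O(t^2/n)=O(1)$. By~\eqref{eq:term}, $\E Y(\tau)\geq n^{-O(1)}$.
\end{proof}

\begin{lemma}\label{lem:moments}
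For each fixed $r$, we have $\E\prod_{j=1}^rY(\tau^j)=e^{o(t)}$, uniformly in $\tau^1,\dots,\tau^r$.
\end{lemma}
\begin{proof}
The product $\prod_jZ_B(\tau^j)$ is the partition function of $B$ for the connected function $f^{\otimes r}$, with terminal assignment $(\tau^1,\dots,\tau^r)$. By Lemma~\ref{lem:tensor}, this function has norm $\|f\|^r$, and the corresponding value of $M$ is $\prod_jM(\tau^j)$. Apply Lemma~\ref{lem:first} to $f^{\otimes r}$.
\end{proof}

\begin{lemma}\label{lem:gadget}
Fix $r$ and $\delta>0$. For all sufficiently large $n$, and any $r$ distributions $\rho_1,\dots,\rho_r$ on assignments to the terminals, there is a gadget from which the repeated hyperarcs have been deleted and which satisfies
\[
\E_{\tau\sim\rho_j}Y(\tau)\geq e^{-\delta t},\qquad\E_{\tau\sim\rho_j}Y(\tau)^2\leq e^{\delta t}\qquad\text{for all }j\in[r].
\]
Here $Y$ is still normalised using the original value of $m$.
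\end{lemma}
\begin{proof}
Let $\delta'>0$ be small, and consider the random gadget. Put $W=\prod_j\E_{\rho_j}Y$. By Lemma~\ref{lem:moments}, both $\E W$ and $\E W^2$ are $e^{o(t)}$. By the Paley--Zygmund inequality, $W\geq e^{-o(t)}$ with probability at least $e^{-o(t)}$. By Lemma~\ref{lem:moments} and Markov's inequality, the probability that $\E_{\rho_j}Y^2>e^{\delta't}$ for some $j$ is at most $e^{-\delta't+o(t)}$.

A hyperarc occurs at most $\Delta$ times. So if more than $\delta't$ hyperarcs repeat earlier ones, there are $\ell=\lceil\delta't/\Delta\rceil$ disjoint pairs of equal hyperarcs. Looking only at the first two positions, the probability of this is at most
\[
\frac{m^{2\ell}}{\ell!}\Big(\frac{\Delta}{m-2\ell}\Big)^{2\ell}\leq\frac{(2\Delta)^{2\ell}}{\ell!}\leq e^{-t}.
\]
Hence some gadget has $W\geq e^{-o(t)}$, has $\E_{\rho_j}Y^2\leq e^{\delta't}$ for all $j$, and has at most $\delta't$ repeated hyperarcs. For this gadget, each factor of $W$ is at most $e^{\delta't/2}$, so each factor is at least $e^{-r\delta't}$. Deleting a repeated hyperarc, while keeping its twin, changes every weight by at most a constant factor. The lemma follows by taking $\delta'$ sufficiently small.
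\end{proof}

\subsection{Proof of Theorem~\ref{thm:simulate}}

Write $J=J_f$ and $a=|\Aut(f)|-1$. We may assume that $G$ has no isolated vertices. Orient its edges arbitrarily.

\paragraph{Ports and links.}
A \emph{port} is a set of $ka$ terminals of a gadget, indexed by the pairs $(i,h)$ with $i\in[k]$ and $h\in\Aut(f)\setminus\{\mathrm{id}\}$, where terminal $(i,h)$ lies in $V_i$. A \emph{link} from one port to another joins each terminal $(i,h)$ of the first port to the terminal $(h^{-1}(i),h)$ of the second, by a chain realising $L_i$. Let $\Lambda(\xi,\xi')>0$ be the weight of a link when the two ports have assignments $\xi$ and $\xi'$. Extending the notation $x(\cdot)$ to ports, the definition~\eqref{eq:J} says that
\[
\pi_{x,y}(\xi,\xi')=x(\xi)\,\Lambda(\xi,\xi')\,y(\xi')\,e^{-J(x,y)}
\]
is a probability distribution for all $x,y\in\M$. Its values are bounded below by a positive constant that depends only on $f$ and $\Delta$.

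\paragraph{The construction.}
Let $\delta>0$ be small. Choose a finite set $\M_0\subseteq\M$ such that every phase agrees with some member of $\M_0$, entry by entry, within a factor $e^{\delta}$. Let $s$ be large and put $n=s^2$.

For $d\in[D]$, consider gadgets with $t=das$, and split their terminals into $d$ \emph{bundles} of $s$ ports. Let $\mathcal D_d$ be the family of distributions in which the ports are independent, and all ports in any one bundle are distributed as one of the two marginals of some $\pi_{x,y}$ with $x,y\in\M_0$. The size of $\mathcal D_d$ is at most $(2|\M_0|^2)^D$, which does not depend on $s$. For large $s$, Lemma~\ref{lem:gadget} gives a gadget $B_d$ for this family. The gadgets $B_1,\dots,B_D$ are fixed, and are built into the algorithm.

To construct $H$, replace each vertex $v$ of $G$ of degree $d$ by a copy of $B_d$. Denote its parameters by $t_v$ and $m_v$, and its normalised partition function by $Y_v$. For each edge $vw$, take an unused bundle at $v$ and one at $w$, and join their ports by $s$ links. Every terminal gains one hyperarc, so $H$ has degree at most $\Delta$. Its hyperarcs are distinct, and it has $O(|E(G)|)$ vertices. If $k=2$, then the gadgets are bipartite and the chains are paths with $2q$ edges, so $H$ is simple and triangle-free. Put $m_H=\sum_vm_v$, and let $N=2s|E(G)|$ be the number of ports. Note that $\sum_vt_v=aN$.

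Summing over the assignments $\tau=(\tau_v)_v$ to all terminals, we have
\begin{equation}\label{eq:Z}
\frac{Z_{f;H}}{\|f\|^{m_H}}=\sum_\tau\prod_vY_v(\tau_v)M(\tau_v)\prod_{\text{links}}\Lambda.
\end{equation}
For a labelling $\mathbf x$ of $G$ by $\M_0$, let $\mathbb P_{\mathbf x}$ be the distribution of $\tau$ in which the linked pairs of ports are independent, and each pair belonging to an edge $vw$ has distribution $\pi_{x_v,x_w}$. Then
\begin{equation}\label{eq:labelled}
\sum_\tau\prod_vY_v(\tau_v)\,x_v(\tau_v)\prod_{\text{links}}\Lambda=e^{s\cdot\val_J(\mathbf x)}\;\E_{\mathbf x}\prod_vY_v(\tau_v).
\end{equation}
Since $G$ is loopless, the marginal $\rho_v$ of $\tau_v$ under $\mathbb P_{\mathbf x}$ belongs to the appropriate family $\mathcal D_d$. Below, the constants in $O(\cdot)$ depend only on $f$ and $\Delta$.

\paragraph{Upper bound.}
We have $M(\tau_v)\leq e^{\delta kt_v}\sum_{x\in\M_0}x(\tau_v)$. Each linked pair of ports is read by two of the functions $Y_v$, so Lemmas~\ref{lem:finner} and~\ref{lem:gadget} give $\E_{\mathbf x}\prod_vY_v\leq\prod_ve^{\delta t_v/2}$. If $s$ is large enough that $|\M_0|\leq e^{\delta s}$, then~\eqref{eq:Z} and~\eqref{eq:labelled} yield
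\[
\log Z_{f;H}-m_H\log\|f\|\leq s\cdot\opt_J(G)+O(\delta)N.
\]

\paragraph{Lower bound.}
Choose a labelling $\mathbf x$ by $\M_0$ with $\val_J(\mathbf x)\geq\opt_J(G)-2ka\delta|E(G)|$. Since $M(\tau_v)\geq x_v(\tau_v)$, the sum in~\eqref{eq:Z} is at least the one in~\eqref{eq:labelled}.

Let $A_v=\{\tau_v:Y_v(\tau_v)\geq e^{-\delta t_v}/2\}$, and let $A=\prod_vA_v$. For large $s$, Lemma~\ref{lem:gadget} and the Paley--Zygmund inequality give $\rho_v(A_v)\geq e^{-4\delta t_v}$. Measure the distance between assignments by the number of ports on which they differ. There are $t_v/a$ ports at $v$, so Lemma~\ref{lem:mcd} shows that the expected distance from $\tau_v$ to $A_v$ is at most $\sqrt{2a\delta}\cdot t_v/a$. Put $\zeta=2\sqrt{2a\delta}$. By Markov's inequality, $\tau$ is within distance $\zeta N$ of $A$ with probability at least $1/2$.

Changing one port changes the probability of an assignment by at most a constant factor. Also, any one assignment has at most $\exp(O(\zeta\log(1/\zeta))N)$ assignments within distance $\zeta N$. It follows that
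\[
\mathbb P_{\mathbf x}(A)\geq\tfrac12\exp\big(-O(\zeta\log(1/\zeta))N\big).
\]
On $A$ we have $\prod_vY_v\geq e^{-O(\delta)N}$. Hence, for large $s$,
\[
\log Z_{f;H}-m_H\log\|f\|\geq s\cdot\opt_J(G)-O(\zeta\log(1/\zeta))N.
\]
Taking $\delta$ sufficiently small, and then $s$ sufficiently large, completes the proof. \qed

\section{Proof of Theorem~\ref{thm:main} and its corollaries}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First suppose that $\Gamma=\{f\}$ and $d=1$. By Lemma~\ref{lem:frustrated}, $J_f$ is frustrated. Take $D$ and $\gamma$ from Theorem~\ref{thm:compact}, and apply Theorem~\ref{thm:simulate} with $\epsilon=\gamma/3$. The hypergraph $H$ has at most $C_1|E(G)|$ vertices, for some constant $C_1$. Let $\log c=\gamma s/(3C_1)$. An approximation of $Z_{f;H}$ within a factor $c^{|V(H)|}$, together with a sufficiently accurate fixed rational approximation of $\log\|f\|$, determines $\opt_{J_f}(G)$ within $\gamma|E(G)|$. This proves hardness, and Theorem~\ref{thm:simulate} gives the stated properties of the instances.

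In general, apply this case at degree $\lfloor\Delta/d\rfloor\geq2$, and replace every hyperarc by a copy of the instance that realises $f$. The partition function is unchanged and the degree is at most $\Delta$. The number of variables grows by at most a constant factor, so it suffices to take $c$ closer to~$1$. If the realisation is repeat-free, then so is the resulting instance.
\end{proof}

For binary functions there is a simple test for symmetry breaking.

\begin{lemma}\label{lem:stability}
Let $f$ be a connected symmetric binary function, and suppose that $(u,u)$ is a phase at degree $\Delta$. Then the Markov chain whose transition probabilities from $b$ to $b'$ are proportional to $f(b,b')u(b')$ has no eigenvalue below $-1/(\Delta-1)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:basic}, the chain is reversible, with stationary distribution $u^p$, and one stationary step has distribution $\nu_{(u,u)}$. Let $z$ be an eigenfunction with eigenvalue $\lambda<0$ and variance $1$. Its mean is $0$. For small $\epsilon$, let $x^\pm(b)=u(b)(1\pm\epsilon z(b))$. Then
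\[
f(x^+,x^-)=\|f\|(1-\lambda\epsilon^2),\qquad\|x^+\|_p\|x^-\|_p=1+(p-1)\epsilon^2+O(\epsilon^3).
\]
Since $f(x^+,x^-)\leq\|f\|\,\|x^+\|_p\|x^-\|_p$, we obtain $-\lambda\leq p-1=1/(\Delta-1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:potts}]
The Potts function $f$ is connected, since $q\geq3$. Suppose that $(u,u)$ is a phase. Then $u$ maximises $f(u,u)=\|u\|_1^2-(1-\beta)\|u\|_2^2$ on the unit sphere of $\ell_p$. Since $1<p\leq2$, the uniform vector is the unique maximiser of $\|u\|_1$ on the non-negative part of this sphere, and it minimises $\|u\|_2$. So $u$ is uniform, and the chain in Lemma~\ref{lem:stability} has the eigenvalue $-(1-\beta)/(q-1+\beta)$. This is below $-1/(\Delta-1)$ exactly when $\beta<1-q/\Delta$, a contradiction. Thus $f$ breaks symmetry, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:random}]
If $f$ breaks symmetry, then Item~2 holds by Theorem~\ref{thm:main}. So suppose that $(u^*,\dots,u^*)$ is a phase. Let $m=\Delta n/k$. The instance $I_n$ is given by a uniformly random bijection between the $\Delta n$ half-edges and the $km$ positions of the constraints.

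Group the assignments by their empirical distribution $\beta$, and by the empirical distribution $\nu$ of the tuples on the constraints, whose average marginal is $\beta$. With $u=\beta^{1/p}$, the calculation in Lemma~\ref{lem:first} shows that the corresponding contribution to $\E Z_{I_n}$ is
\[
\binom{n}{n\beta}\binom{m}{m\nu}\prod_bf(b)^{m\nu(b)}\Big/\binom{km}{km\beta}=f(u,\dots,u)^m\exp\big(-m\KL(\nu\|\nu_{(u,\dots,u)})+O(\log n)\big).
\]
There are $n^{O(1)}$ such terms, and there is an admissible $\nu$ within $O(1/n)$ of $\nu_{(u^*,\dots,u^*)}$. Hence $\log\E Z_{I_n}=m\log\|f\|+O(\log n)$. The same upper bound for $f\otimes f$, together with Lemma~\ref{lem:tensor}, gives $\E Z_{I_n}^2\leq n^{O(1)}\|f\|^{2m}$. So $Z_{I_n}\geq\E Z_{I_n}/2$ with probability at least $n^{-O(1)}$.

Since $f$ is positive, exchanging the images of two half-edges changes $\log Z_{I_n}$ by $O(1)$. By the bounded-differences inequality for random permutations~\cite{McD}, $\log Z_{I_n}$ is within $n^{2/3}$ of its mean, except with probability $e^{-\Omega(n^{1/3})}$. Its mean is therefore at least $\log\E Z_{I_n}-o(n)$. By Jensen's inequality it is at most $\log\E Z_{I_n}$, and Item~1 follows.
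\end{proof}

\end{document}
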